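\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\E}{\mathbb E}
\newcommand{\poi}{\textsf{Pois}}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}

\title{Weighted Set Cover Beyond the Greedy Bound\\ via Recommended Poisson Tickets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized $(\ln k-\Omega(\ln\ln\ln\ln k))$-approximation for weighted Set Cover with sets of size at most $k$. The guarantee is relative to the standard LP. The greedy ratio $H_k=\ln k+O(1)$ dates from the 1970s. It had been improved only by a vanishing term of order $(\log^2 k)/k$ for general costs (SOSA 2023, Gupta-Lee-Li), and by a constant for unit costs (ISAAC 2011, F\"urer-Yu). Our result settles whether the best possible ratio, or the integrality gap, lies within an additive constant of the greedy bound: neither does. The main tool is a rounding scheme whose two rounds are strongly negatively correlated. It resembles the recommended Poisson tickets of Im and Shadloo (SODA 2020) for scheduling.
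\end{abstract}

\section{Introduction}

Set Cover is one of the oldest problems in approximation algorithms. The input is a universe $U$ and a family $\cS$ of subsets of $U$, where each set $S$ has a cost $w_S\ge0$. The goal is to find a cheapest subfamily whose union is $U$. In \emph{$k$-Set Cover} every set has at most $k$ elements.

The greedy algorithm has ratio $H_k=1+\frac12+\dots+\frac1k$. The unit-cost analysis goes back to Johnson~\cite{Johnson}, Stein~\cite{Stein} and Lov\'asz~\cite{Lovasz}, and the weighted one to Chv\'atal~\cite{Chvatal}. The same bound holds for the integrality gap of the standard LP. In the other direction, Trevisan~\cite{Trevisan}, building on Feige~\cite{Feige}, proved hardness of approximation within $\ln k-O(\ln\ln k)$. The leading term is therefore known, and the question is what comes after it.

For unit costs, a long line of work combined greedy with local search for set packing. Duh and F\"urer~\cite{DuhFurer} reached $H_k-1/2$, and F\"urer and Yu~\cite{FurerYu} obtained a saving that tends to about $0.6402$. For general costs much less was known. Hassin and Levin~\cite{HassinLevin} saved an inverse polynomial in $k$. Gupta, Lee and Li~\cite{GLL} then used non-oblivious local search to save $1/(8k)-\epsilon$, and $\Omega((\log^2k)/k)$ with larger moves. They asked where the truth lies between $H_k$ and Trevisan's bound.

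To our knowledge, no earlier algorithm saves a positive constant for general costs, and none saves more than a constant even for unit costs. In particular, it was open whether $\ln k-O(1)$ is the best possible ratio.

\subsection{Our Results}

A \emph{fractional cover} is a vector $x\ge0$ with $\sum_{S\ni v}x_S\ge1$ for all $v\in U$. It is \emph{exact} if all these constraints hold with equality.

\begin{theorem}\label{thm:main}
Let $x$ be a fractional cover of cost $W=\sum_Sw_Sx_S$, and let $k\ge16$ satisfy $\sum_Sw_Sx_S|S|\le kW$. A randomized algorithm finds a cover of expected cost at most
\[
\Big(\ln k-\tfrac1{10}\ln\ln\ln\ln k+19\Big)\,W .
\]
Its expected running time is polynomial in the input size and $k$. In particular, the expression in parentheses bounds both the approximation ratio and the integrality gap for weighted $k$-Set Cover.
\end{theorem}

The saving over $H_k$ thus tends to infinity. It does so very slowly, and it becomes positive only for astronomically large $k$. We do not close the remaining gap to Trevisan's bound. Using the algorithm of~\cite{GLL} for the finitely many smaller values of $k$, we also get a single constant $\epsilon>0$ such that weighted $k$-Set Cover has an $(H_k-\epsilon)$-approximation for every $k\ge2$.

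Since only the average set size matters, the theorem also improves the classical bound $n(1+\ln(\delta+1))/(\delta+1)$ on the domination number~\cite{AlonSpencer}. That bound is tight to first order~\cite{Alon}.

\begin{corollary}
Every $n$-vertex graph of minimum degree $\delta\ge15$ has a dominating set of size at most $(\ln k-\frac1{10}\ln\ln\ln\ln k+19)\,n/k$, where $k=\delta+1$.
\end{corollary}
\begin{proof}
Each vertex $v$ selects $k$ vertices of its closed neighborhood. Let $S_u$ consist of the vertices that selected $u$. These $n$ sets have average size $k$, and $x\equiv1/k$ is a fractional cover.
\end{proof}

The improvement comes from a new rounding scheme, which we now state. For an exact fractional cover $x$, the \emph{codegree} of two elements is $c(u,v):=\sum_{S\ni u,v}x_S$, so that $c(v,v)=1$. The scheme has two parameters, an integer $s\ge100$ and a real $L\ge s$. They determine
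\begin{equation}\label{eq:params}
\rho:=se^{-L},\qquad h:=s^4,\qquad \theta:=L^{-120h}.
\end{equation}

\begin{definition}\label{def:eligible}
Two distinct elements form a \emph{heavy pair} if their codegree is at least $\theta$. For $v\in S$, let $\deg_S(v)$ be the number of elements of $S$ that form a heavy pair with $v$, and let $P(S):=\sum_{v\in S}\deg_S(v)$. We call $v$ \emph{eligible} in $S$ if
\[
\rho|S|\le s^3,\qquad \rho^2P(S)\le\tfrac14,\qquad \rho\deg_S(v)\le\tfrac14 .
\]
We call $v$ \emph{served} if the sets in which it is eligible have total $x$-value at least $1/2$.
\end{definition}

\begin{theorem}\label{thm:rounding}
Let $x$ be an exact fractional cover of a finite set $V_0$. There is a randomized procedure that issues \emph{tickets} to sets in two rounds, and \emph{flags} some sets, with the following properties.
\begin{enumerate}
\item (Independent First Round) The first-round tickets of the sets $S$ form independent Poisson processes of rates $x_S$ on the time interval $[0,L]$.
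\item (Bounded Marginals) Each set $S$ receives at most $x_S$ second-round tickets in expectation.
\item (Rare Flags) Each set $S$ is flagged with probability at most $\rho|S|/L^7$.
\item (Strong Negative Correlation) Call an element \emph{exposed} if the flagged sets containing it have total $x$-value at least $1/(sL)$. For every served element $v$,
\[
\Pr[\text{no set containing $v$ receives a ticket, and $v$ is not exposed}]\le\frac3s\,e^{-L}.
\]
\end{enumerate}
The expected running time is polynomial in the input size and $e^{Lh}$.
\end{theorem}

The first two properties say that the scheme costs no more than independent sampling for $L+1$ units of time. Such sampling would miss $v$ with probability $e^{-L-1}$. By the fourth property, our second round instead reduces the probability by a factor of order $s$, which independent sampling achieves only after $\ln s-O(1)$ further units of time. The exceptions are the exposed elements, and the third property makes them cheap to cover separately.

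\subsection{Our Techniques}

We begin with two earlier ideas, one that our scheme resembles and one on which we build.

\smallskip\noindent
\textbf{Recommended Poisson Tickets~\cite{ImShadloo}.}
Bansal, Srinivasan and Svensson~\cite{BSS} showed that strong negative correlation can beat independent rounding in scheduling. Im and Shadloo obtained much stronger correlation with a device inspired by the fair contention resolution of Feige and Vondr\'ak~\cite{FeigeVondrak}. They write the Poisson number of tickets for a job on a machine as a product $B\cdot\tilde N$. The indicator $B$ records whether a group recommends the job. The number $\tilde N$ of \emph{potential} tickets is inflated by the inverse probability of that recommendation. The marginals are thus unchanged, while the joint law of the recommendations can be chosen to create negative correlation. The process is repeated on the jobs that remain.

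\smallskip\noindent
\textbf{The Harmonic Potential~\cite{BGRS,GLL}.}
Analyses of iterated sampling and of non-oblivious local search charge $H_N$ to a set that has $N$ elements left. This potential falls faster than the cost rises whenever a single step removes several elements of one set. Gupta, Lee and Li force such steps by making larger moves. We use the same surplus, but as a measure of how correlated the instance is.

\smallskip\noindent
\textbf{Our Approach: Recommendation by Surviving Groups.}
We write our tickets in the same product form $B\cdot\tilde N$, with a different source of the recommendation. Each potential second-round ticket of a set $S$ carries a random \emph{group} $A\subseteq S$. The group recommends $S$ if the first round missed all of its elements. This is rare, and we inflate the number of potential tickets accordingly. A second-round ticket is then negatively correlated with every first-round ticket that meets its group.

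To see the gain, suppose the first round missed $v$. Every group containing $v$ is now $e^L$ times more likely to recommend than it was a priori. A group contains $v$ with probability $\rho$, so $v$ sees second-round tickets at a rate of order $\rho e^L=s$ instead of $1$.

This calculation gives only the mean of the rate, and we need the rate to be concentrated. There are two obstacles. First, groups in different sets containing $v$ may share elements. We therefore allow no heavy pair inside a group, so that any given element accompanies $v$ only in sets of total value below $\theta$. Second, survivors may come in rare, huge clumps that dominate the second moment. For this reason groups consult a \emph{shadow} of the first round. Once a set holds far more survivors than expected, we flag it, and in the shadow its elements no longer die together. This recalls the de-grouping that Im and Shadloo use in their analysis, although here it is part of the algorithm and serves to truncate a martingale. We do not use their rounding theorem as a black box.

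\subsection{Applying Theorem~\ref{thm:rounding} to Set Cover}

The LP relaxation is
\[
\min\sum_Sw_Sx_S\qquad\text{subject to}\qquad\sum_{S\ni v}x_S\ge1\quad\forall v\in U,\qquad x\ge0 .
\]
Recall what independent rounding gives. Sampling each set at rate $x_S$ for time $T=\ln(k/s)$ costs at most $TW$. It leaves an average set with $s$ uncovered elements, and greedy finishes at cost about $W\ln s$. The total is $(\ln k+O(1))W$ for every choice of $s$.

We treat the last $L$ units of sampling as the first round of Theorem~\ref{thm:rounding}. If nearly all elements are served, the second round leaves an average set with $O(1)$ uncovered elements. Greedy then costs $O(W)$, and we have saved $W\ln s$.

The difficulty is that heavy pairs may be common at time $T-L$. They can be extremely rare in the input and still dominate later, because the two elements of a heavy pair tend to survive together. We show that they can neither appear nor persist without lowering the harmonic potential. So either the potential has already gained $\ln s$, or heavy pairs are rare for most values of $L$ in a rapidly growing sequence. This is an energy-increment argument of the kind familiar from regularity lemmas. The sequence needs polynomially many terms in $s$, each a power of the previous one, and it must stay below $\ln k$. This is the source of the four logarithms.

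\subsection{Other Related Work}

Savings are known in terms of other parameters. Slav\'ik~\cite{Slavik} showed that unit-cost greedy has ratio $\ln|U|-\ln\ln|U|+\Theta(1)$. Srinivasan~\cite{Srinivasan} improved randomized rounding when the optimum is large. Krivelevich~\cite{Krivelevich} and Saket and Sviridenko~\cite{SaketSviridenko} gave better ratios when every element lies in few sets. None of these gives an unbounded saving in terms of $k$ alone. The theme that locally sparse hypergraphs admit better-than-greedy solutions goes back to Ajtai et al.~\cite{AKPSS}; our theorem makes no sparsity assumption. Strong negative correlation has been developed further for scheduling and online matching~\cite{Harris,HLRV}.

\subsection{Organization}

Section~\ref{sec:scheme} describes the ticket scheme, and Section~\ref{sec:scheme-proof} proves Theorem~\ref{thm:rounding}. Section~\ref{sec:algo} gives the algorithm for Set Cover. Section~\ref{sec:analysis} analyzes it and proves Theorem~\ref{thm:main}.

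\section{A Ticket Scheme with Strong Negative Correlation}\label{sec:scheme}

\subsection{Preliminaries}

Families of sets are indexed, so repeated sets and empty sets are allowed. We write $\poi(\lambda)$ for the Poisson distribution with mean $\lambda$, and assume that standard distributions can be sampled in unit time. We use Dynkin's formula in the following form.

\begin{fact}\label{fact:dynkin}
Consider a process with finitely many states that evolves by \emph{moves}, whose bounded rates may depend on the time and on the past. Let $f_t$ be a function of $t$ and the current state that is smooth in $t$. Its \emph{drift} is $\partial_tf+\sum_{\text{moves}}(\text{rate})\cdot(\text{change in }f)$. Then $M_t:=f_t-f_0-\int_0^t\text{drift}$ is a martingale, and
\[
\E M_t^2=\E\int_0^t\sum_{\text{moves}}(\text{rate})\cdot(\text{change in }f)^2 .
\]
\end{fact}

\begin{definition}
A \emph{random group} of $S$ contains each element of $S$ independently with probability $\rho$. It equals $A\subseteq S$ with probability $a_S(A):=\rho^{|A|}(1-\rho)^{|S|-|A|}$. A group is \emph{valid} if it has at most $h$ elements and contains no heavy pair.
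\end{definition}

\subsection{Rounding Algorithm}

Let $Q:=L^7$. The procedure is given in Figure~\ref{fig:scheme}. Flags affect only the shadow: a first-round ticket of a flagged set is still a ticket.

\begin{figure}[h]
\centering
\fbox{\parbox{0.95\textwidth}{
\textbf{First round}, during $t\in[0,L]$.
\begin{enumerate}
\item Each set $S$ receives tickets from a Poisson process of rate $x_S$. Each pair $(u,S)$ with $u\in S$ also has a \emph{private} Poisson clock of rate $x_S$. All these processes are independent.
\item Maintain a \emph{shadow} $V_t\subseteq V_0$, and let $Z_S(t):=\rho e^t|S\cap V_t|$. Flag $S$ permanently as soon as $Z_S(t)\ge Q$.
\item When an unflagged set receives a ticket, delete all its elements from the shadow. When the private clock of $(u,S)$ rings and $S$ is flagged, delete $u$ from the shadow.
\end{enumerate}
\textbf{Second round.}
\begin{enumerate}
\setcounter{enumi}{3}
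\item For each set $S$ and each valid group $A\subseteq S$, independently generate
$\tilde N_{S,A}\sim\poi\big(\frac12x_S\,a_S(A)\,e^{L|A|}\big)$ \emph{potential} tickets.
\item Let $B_A:=\one[A\subseteq V_L]$ indicate that $A$ \emph{recommends} its set. Give $S$ exactly $\sum_AB_A\tilde N_{S,A}$ second-round tickets.
\end{enumerate}}}
\caption{The two rounds of the ticket scheme.}\label{fig:scheme}
\end{figure}

\section{Proof of Theorem~\ref{thm:rounding}}\label{sec:scheme-proof}

The moves of the shadow are the events in Step~3. We identify a move with the set $D\subseteq V_t$ that it deletes, and write $r_D$ for its current rate.

\begin{observation}\label{obs:moves}
The following hold at all times.
\begin{enumerate}
\item[(a)] Each $u\in V_t$ is deleted at total rate exactly $1$.
\item[(b)] Every move satisfies $\rho e^t|D|\le Q$.
\item[(c)] For $A\subseteq V_t$, the moves that meet $A$ have total rate at least $|A|-\sum_{\{u,u'\}\subseteq A}c(u,u')$, where the sum is over pairs of distinct elements.
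\end{enumerate}
\end{observation}
\begin{proof}
Every set $S\ni u$ contributes rate $x_S$ to the deletion of $u$, whether or not it is flagged. This gives (a). An unflagged set has $Z_S<Q$, and a private move has $\rho e^t|D|\le s\le Q$. This gives (b). For (c), let $d=|S\cap A|$. The set $S$ contributes $x_S\one[d\ge1]$ if it is unflagged, and $x_Sd$ otherwise. Both are at least $x_S\big(d-\binom d2\big)$, and we sum over $S$.
\end{proof}

\subsection{First Three Properties and Running Time}

The first property holds by construction. For the second, let $A$ be a valid group. By Observation~\ref{obs:moves}(c), as long as $A\subseteq V_t$ it is hit at rate at least $|A|-h^2\theta/2$. Since $Lh^2\theta\le1$, we get
\[
\Pr[B_A=1]\le e^{-L|A|+Lh^2\theta/2}\le2e^{-L|A|}.
\]
Potential tickets are independent of the first round. Hence $S$ receives at most $x_S\sum_Aa_S(A)\le x_S$ second-round tickets in expectation.

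By Observation~\ref{obs:moves}(a), $Z_S(t)$ is a nonnegative martingale starting at $\rho|S|$. The maximal inequality shows that it reaches $Q$ with probability at most $\rho|S|/Q$. This is the third property.

For the running time, note that $\sum_Sx_S|S|=|V_0|$. So the first round has $O(L|V_0|)$ events on nonempty sets in expectation, and flagging times can be computed between events. To generate the potential tickets of $S$, draw $\poi(\frac12x_Se^{Lh})$ random groups, and keep each valid group $A$ with probability $e^{L(|A|-h)}$.

\subsection{Fourth Property}

Fix a served element $v$. Let $\cS_v$ be the family of sets in which $v$ is eligible, so that $\frac12\le\sum_{S\in\cS_v}x_S\le1$. Let $\mathcal E$ be the event in the fourth property.

\subsubsection{Proof Outline}

We split $\mathcal E$ according to whether $v$ stays in the shadow. If it does not, it was deleted by a private clock, which is unlikely for an element that is not exposed. If it does, we follow the rate of second-round tickets that $v$ can expect as the first round unfolds. This rate is a submartingale that starts at $\Omega(s)$, and we show that its fluctuations are small.

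\subsubsection{Case $v\notin V_L$}

\begin{lemma}\label{lem:out}
$\Pr[\mathcal E\wedge v\notin V_L]\le e^{-L}/s$.
\end{lemma}
\begin{proof}
Condition on no set containing $v$ receiving a first-round ticket. This has probability $e^{-L}$ and does not affect the other Poisson processes. Now $v$ can leave the shadow only through a private clock. The rate of this is the total value of the flagged sets containing $v$. Flags are permanent, so on $\mathcal E$ this rate is always below $1/(sL)$. The probability of a deletion at a moment when the rate is below $1/(sL)$ is at most $L\cdot1/(sL)$.
\end{proof}

\subsubsection{Case $v\in V_L$}

\begin{lemma}\label{lem:condition}
We have $\Pr[v\in V_L]=e^{-L}$. Conditioned on this event, the shadow evolves by the same rules, except that all moves deleting $v$ are suppressed.
\end{lemma}
\begin{proof}
The density of a history is the product of the rates of the moves that occur, multiplied by $\exp(-\int_0^L\text{total rate})$. Consider a history that never deletes $v$. By Observation~\ref{obs:moves}(a), suppression lowers its total rate by exactly $1$ at all times. So its densities in the two processes differ by the constant factor $e^{-L}$.
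\end{proof}

We write $\E_v$ and $\Pr_v$ for the conditioned process. Let $q:=2h+1$.

\begin{lemma}\label{lem:moment}
For all $S\in\cS_v$ and $t\le L$, we have $\E_v(1+Z_S(t))^q\le e\,L^{51h}$.
\end{lemma}
\begin{proof}
Write $Z=Z_S(t)$. Between moves, $Z$ grows at speed $Z$. A move $D$ lowers it by $y_D:=\rho e^t|D\cap S|\le Q$. Summing over all moves, including the suppressed ones, gives $\sum_Dr_Dy_D=Z$. The suppressed moves have total rate $1$. So the remaining moves satisfy
\[
\sum_Dr_Dy_D\ge Z-Q,\qquad\sum_Dr_Dy_D^2\le QZ .
\]
Let $b:=q^2QL$. For $0\le y\le z$, Taylor's theorem gives $(z-y)^q\le z^q-qyz^{q-1}+\binom q2y^2z^{q-2}$. The drift of $(b+Z)^q$ is therefore at most
\[
qQ(b+Z)^{q-1}+\tbinom q2QZ(b+Z)^{q-2}\le q^2Q(b+Z)^{q-1}\le(b+Z)^q/L .
\]
By Fact~\ref{fact:dynkin} and Gronwall's inequality, $\E_v(b+Z_S(t))^q\le e\,(b+Z_S(0))^q$. Eligibility gives $Z_S(0)\le s^3\le b$. Finally, $q\le3h\le3L^4$, so $2b\le18L^{16}\le L^{17}$ and $(2b)^q\le L^{51h}$.
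\end{proof}

Define
\[
Y(t):=e^L\sum_{S\in\cS_v}x_S\sum_{\substack{A\subseteq S\text{ valid}\\ v\in A}}a_S(A)\,e^{t(|A|-1)}\,\one[A\subseteq V_t].
\]
Given the first round, the number of second-round tickets on sets containing $v$ is Poisson with mean at least $Y(L)/2$.

\begin{lemma}\label{lem:start}
$Y(0)\ge s/4$.
\end{lemma}
\begin{proof}
Let $S\in\cS_v$, and let $A$ be a random group of $S$ conditioned on $v\in A$. It can be invalid in three ways.
\begin{itemize}
\item It has at least $h$ other elements. This has probability at most $\rho|S|/h\le1/s\le1/8$.
\item It contains a heavy pair involving $v$. This has probability at most $\rho\deg_S(v)\le1/4$.
\item It contains another heavy pair. This has probability at most $\rho^2P(S)/2\le1/8$.
\end{itemize}
So it is valid with probability at least $1/2$. Hence $Y(0)\ge e^L\rho\cdot\frac12\sum_{S\in\cS_v}x_S\ge s/4$.
\end{proof}

\begin{lemma}\label{lem:concentration}
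$\Pr_v[Y(L)<s/8]\le1/s$.
\end{lemma}
\begin{proof}
The term of $Y$ for a group $A\subseteq V_t$ grows at relative speed $|A|-1$. In the conditioned process it is destroyed only when an element of $A\setminus\{v\}$ is deleted, which happens at rate at most $|A|-1$. So $Y$ has nonnegative drift. By Fact~\ref{fact:dynkin},
\[
Y(L)\ge Y(0)+M_L,\qquad\text{where}\qquad\E_vM_L^2=\E_v\int_0^L\sum_Dr_D\,\Lambda_D^2\,dt
\]
and $\Lambda_D$ is the sum of the current terms of $Y$ whose group meets $D$.

Fix $t$. For $u\in V_t\setminus\{v\}$, let $\omega(u)$ be the sum of the current terms whose group contains $u$. Such a group consists of $u$, $v$ and at most $h$ further elements of $S\cap V_t$. Using $a_S(A)\le\rho^{|A|}$, we get
\begin{equation}\label{eq:omega}
\omega(u)\le\rho e^L\cdot\rho e^t\sum_{S\in\cS_v:\,u\in S}x_S\sum_{i=0}^h\frac{Z_S^i}{i!}
\le s\,\rho e^t\sum_{S\in\cS_v:\,u\in S}x_S(1+Z_S)^h .
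\end{equation}
Let $X:=\sum_{S\in\cS_v}x_S(1+Z_S)^q$. The values $x_S$ here sum to at most $1$, so H\"older's inequality gives $\sum_{S\in\cS_v}x_S(1+Z_S)^a\le X^{a/q}$ for $0<a\le q$.

We now bound $\Lambda_D\le\sum_{u\in D}\omega(u)$ in two ways. First, each element is deleted at rate at most $1$, so by (\ref{eq:omega}),
\[
\sum_Dr_D\Lambda_D\le\sum_{u\in V_t\setminus\{v\}}\omega(u)\le s\sum_{S\in\cS_v}x_SZ_S(1+Z_S)^h\le sX^{(h+1)/q}.
\]
Second, $\omega(u)=0$ unless $c(u,v)<\theta$, because groups are valid. If $c(u,v)<\theta$, the sets in (\ref{eq:omega}) have total value below $\theta$, and Cauchy--Schwarz gives $\omega(u)\le s\rho e^t\sqrt\theta\,X^{h/q}$. By Observation~\ref{obs:moves}(b),
\[
\max_D\Lambda_D\le sQ\sqrt\theta\,X^{h/q}.
\]
Multiplying the two bounds gives $\sum_Dr_D\Lambda_D^2\le s^2Q\sqrt\theta\,X$. Lemma~\ref{lem:moment} now yields
\[
\E_vM_L^2\le L\cdot s^2L^7\cdot L^{-60h}\cdot eL^{51h}=e\,s^2L^{8-9h}.
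\]
By Lemma~\ref{lem:start} and Chebyshev's inequality, $\Pr_v[Y(L)<s/8]\le64e\,L^{8-9h}\le1/s$.
\end{proof}

\subsubsection{Combining the Two Cases}

Given $v\in V_L$, the second round misses $v$ with probability at most $1/s+e^{-s/16}$. This is at most $2/s$ because $s\ge100$. By Lemma~\ref{lem:condition}, $\Pr[\mathcal E\wedge v\in V_L]\le2e^{-L}/s$. Adding the bound of Lemma~\ref{lem:out} proves the fourth property, and with it Theorem~\ref{thm:rounding}.

\section{Set Cover: Rounding Algorithm}\label{sec:algo}

We may assume $W>0$. We first make $x$ exact. Let $d_v:=\sum_{S\ni v}x_S\ge1$. For $\xi$ uniform in $(0,1)$, the subset $\{v\in S:\xi\le1/d_v\}$ takes at most $|S|+1$ values. Replace $S$ by these subsets, each of cost $w_S$, and divide $x_S$ among them according to their probabilities. Every element now has coverage exactly $1$. The cost $W$ is unchanged, and $\sum_Sw_Sx_S|S|$ has not increased. Buying a subset means buying the original set.

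Let
\[
s:=\big\lfloor(\ln\ln\ln k)^{1/10}\big\rfloor .
\]
If $s<100$, we simply run greedy. Otherwise, with $h=s^4$ as before, define
\[
T:=\ln(k/s),\qquad m:=s^9,\qquad L_0:=s,\qquad L_{i+1}:=L_i^{121h}.
\]

\begin{observation}\label{obs:scales}
We have $L_m\le T$. For every $i<m$, we have $L_{i+1}-L_i\ge L_i^{120h}$ and $e^{L_ih}\le k$.
\end{observation}
\begin{proof}
For $s\ge100$,
\[
\ln\ln L_m=s^9\ln(121s^4)+\ln\ln s\le s^{10}/2\le\tfrac12\ln\ln\ln k .
\]
Hence $L_m\le\exp(\sqrt{\ln\ln k})\le\frac12\ln k\le T$. The second claim is immediate. The third follows from $L_ih\le L_i^5\le L_{i+1}\le T$.
\end{proof}

The algorithm picks $i\in\{0,\dots,m-1\}$ uniformly at random, sets $L:=L_i$, and runs three phases.

\smallskip\noindent
\textbf{Phase 1.} During $[0,T]$, each set $S$ receives Poisson tickets at rate $x_S$. We buy a set when it receives a ticket, provided it contains an uncovered element at that moment. Let $U_t$ be the set of elements that are uncovered at time $t$.

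\smallskip\noindent
\textbf{Phase 2.} Apply Theorem~\ref{thm:rounding} with parameters $s$ and $L$ to $V_0:=U_{T-L}$ and the sets $S\cap V_0$. Its first-round tickets are the Phase~1 tickets of the interval $[T-L,T]$. Buy every set that receives a second-round ticket.

\smallskip\noindent
\textbf{Phase 3.} Cover the remaining elements greedily. That is, repeatedly buy a set of minimum cost per newly covered element.

\smallskip
Restricting to $V_0$ preserves exactness and codegrees, so Phase~2 is well defined. The process $(U_t)$ does not depend on $i$. By Observation~\ref{obs:scales}, the expected running time is polynomial in the input size and $k$.

\section{Set Cover: Analysis}\label{sec:unused}\label{sec:analysis}

For a random quantity $f(S)$ attached to each set, write
\[
\avg f:=\frac1W\sum_Sw_Sx_S\,\E f(S).
\]
This is an expectation over the algorithm and over a random set, so Jensen's inequality and Cauchy--Schwarz apply to it. Let $N_t=N_t(S):=|S\cap U_t|$. Each element survives to time $t$ with probability $e^{-t}$, so
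\begin{equation}\label{eq:size}
\avg{N_t}\le ke^{-t}.
\end{equation}
We set $H_0:=0$, and use the elementary bounds $H_N\le N$, $H_N\le2\sqrt N$ and $H_N\le\ln(2N+1)$. We analyze Phase~3 with Chv\'atal's dual fitting~\cite{Chvatal}.

\begin{fact}\label{fact:greedy}
Suppose subsets $C_j\subseteq S_j$ of input sets, with values $z_j\ge0$, fractionally cover $U'\subseteq U$. Then greedy covers $U'$ at cost at most $\sum_jz_jw_{S_j}H_{|C_j|}$.
\end{fact}
\begin{proof}
Split the cost of each purchased set equally among the elements of $U'$ that it newly covers. The $\ell$-th last element of $C_j\cap U'$ to be covered pays at most $w_{S_j}/\ell$. Sum over $\ell$, multiply by $z_j$, and sum over $j$.
\end{proof}

If $s<100$, this fact bounds the cost by $W\ln(2k+1)\le(\ln k+1.1)W$. Since $\frac1{10}\ln\ln\ln\ln k<\ln100<5$ in this case, Theorem~\ref{thm:main} holds. We assume $s\ge100$ from now on.

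We measure correlation through the fraction of a set's uncovered elements that one ticket removes. If $N_t(S)>0$, then for each set $R$ let $\delta_R:=|R\cap S\cap U_t|/N_t$. Exactness gives $\sum_Rx_R\delta_R=1$. Define
\begin{equation}\label{eq:J}
J_t(S):=\sum_Rx_R\delta_R^2=\frac1{N_t^2}\sum_{u,v\in S\cap U_t}c(u,v),
\end{equation}
where the last sum is over ordered pairs and includes $u=v$. If $N_t=0$, let $J_t:=0$. Finally, let
\[
\Delta:=\avg{\int_0^TJ_t\,dt}.
\]

The following is our main lemma. Let $\mathrm{ALG}$ denote the cost of the returned cover.

\begin{lemma}\label{lem:main}
Both of the following bounds hold.
\begin{enumerate}
\item[(A)] $\E[\mathrm{ALG}]\le(\ln k+3-\Delta/2)\,W$.
\item[(B)] $\E[\mathrm{ALG}]\le(\ln k-\ln s+10+80\Delta/s)\,W$.
\end{enumerate}
\end{lemma}

If $\Delta>2\ln s$, we use (A). Otherwise $80\Delta/s\le160(\ln s)/s<7.5$, and we use (B). In both cases $\E[\mathrm{ALG}]\le(\ln k-\ln s+17.5)W$. Since $\ln s\ge\frac1{10}\ln\ln\ln\ln k-0.01$, Theorem~\ref{thm:main} follows. It remains to prove the lemma.

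\subsection{Proof of Lemma~\ref{lem:main}(A)}

Let $\Psi(N):=H_N+\frac12\sum_{\ell=1}^N\ell^{-2}$. If a ticket removes $d=\delta N$ of the $N\ge1$ uncovered elements of $S$, then
\[
\Psi(N)-\Psi(N-d)\ge\sum_{\ell=0}^{d-1}\Big(\frac1N+\frac\ell{N^2}\Big)+\frac d{2N^2}=\delta+\frac{\delta^2}2 .
\]
So $\Psi(N_t)$ has drift at most $-\one[N_t>0]-J_t/2$. By Fact~\ref{fact:dynkin},
\[
\avg{\int_0^T\one[N_t>0]\,dt}+\avg{H_{N_T}}\le\avg{\Psi(|S|)}-\frac\Delta2
\le\ln(2k+1)+\frac{\pi^2}{12}-\frac\Delta2\le\ln k+2-\frac\Delta2 .
\]
The first term on the left, multiplied by $W$, is the expected cost of Phase~1. The second, multiplied by $W$, bounds the expected cost of Phase~3; apply Fact~\ref{fact:greedy} to the subsets $S\cap U_T$ with values $x_S$. Phase~2 costs at most $W$ in expectation, by the second property of Theorem~\ref{thm:rounding}. This proves (A).

\subsection{Proof of Lemma~\ref{lem:main}(B)}

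Phases~1 and~2 together cost at most $(T+1)W$ in expectation. To bound Phase~3, fix $i$. This fixes $L$ and the parameters in (\ref{eq:params}). Let
\[
F_t(S):=\frac{|\{(u,v)\in(S\cap U_t)^2:\ c(u,v)\ge\theta\}|}{N_t^2},
\]
with $F_t:=0$ if $N_t=0$. Also let $\Delta_i:=\big\langle\int_{T-L_{i+1}}^{T-L_i}J_t\,dt\big\rangle$. These time intervals lie in $[0,T]$ and do not overlap, so $\sum_{i<m}\Delta_i\le\Delta$. We postpone the proof of the next lemma to Section~\ref{sec:heavy}.

\begin{lemma}\label{lem:heavy}
$\avg{F_{T-L}}\le10\Delta_i$.
\end{lemma}

Write $S^0:=S\cap V_0$ and $n:=|S^0|$. Eligibility and $P$ refer to the sets $S^0$. By (\ref{eq:size}),
\begin{equation}\label{eq:size2}
\avg{N_T}\le s,\qquad\avg{e^{-L}n}\le s,\qquad\avg{\rho n}\le s^2 .
\end{equation}
An element that reaches Phase~3 lies in $U_T$, and it falls into at least one of three classes. For each class we exhibit a fractional cover by subsets and bound its contribution in Fact~\ref{fact:greedy}.

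\subsubsection{Elements that are exposed}

Take the subsets $S\cap U_T$ of the flagged sets, with values $sL\,x_S$. They cover this class by the definition of exposure. By the third property and (\ref{eq:size2}), $\avg{\one[S\text{ flagged}]}\le s^2/L^7$. Cauchy--Schwarz bounds the contribution, in units of $W$, by
\[
sL\avg{\one[S\text{ flagged}]\cdot2\sqrt{N_T}}\le2sL\sqrt{\frac{s^2}{L^7}\cdot s}\le2 .
\]

\subsubsection{Elements that are served and not exposed}

Take the intersection of each set $S$ with this class, with value $x_S$. Given $V_0$, the fourth property bounds the expected size of this subset by $3e^{-L}n/s$. Using $H_N\le N$ and (\ref{eq:size2}), the contribution is at most $3$.

\subsubsection{Elements that are not served}

Let $C_S$ consist of the elements of $S\cap U_T$ that are not eligible in $S^0$, and give it value $2x_S$. An element that is not served is ineligible in sets of total value more than $1/2$, so these subsets cover the class. Condition on $V_0$. Eligibility is now determined, and each element of $V_0$ lies in $U_T$ with probability $e^{-L}$. There are three cases for $S$.
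\begin{itemize}
\item If $\rho n>s^3$, then $e^{-L}n>s^2$. So $\E H_{|C_S|}\le2\sqrt{e^{-L}n}\le2e^{-L}n/s$.
\item If $\rho n\le s^3$ and $\rho^2P(S^0)>\frac14$, then $\E H_{|C_S|}\le e^{-L}n\le s^2\le4s^2\rho^2P(S^0)$.
\item Otherwise, an ineligible element has $\rho\deg_{S^0}(v)>\frac14$. There are at most $4\rho P(S^0)$ such elements, so $\E H_{|C_S|}\le4\rho^2P(S^0)$.
\end{itemize}
In the last two cases, $\rho^2P(S^0)\le\rho^2n^2F_{T-L}\le s^6F_{T-L}$. So in all cases
\[
\E\big[H_{|C_S|}\mid V_0\big]\le2e^{-L}n/s+4s^8F_{T-L}.
\]
By (\ref{eq:size2}) and Lemma~\ref{lem:heavy}, the contribution is at most $2(2+40s^8\Delta_i)$.

\medskip
Adding the three classes, Phase~3 costs at most $(9+80s^8\Delta_i)W$ in expectation for the given $i$. The average of $\Delta_i$ over the $m=s^9$ choices of $i$ is at most $\Delta/s^9$. Therefore
\[
\E[\mathrm{ALG}]\le(T+1+9+80\Delta/s)\,W,
\]
which is (B).

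\subsubsection{Proof of Lemma~\ref{lem:heavy}}\label{sec:heavy}

We first show that the fraction of heavy pairs grows slowly unless $J_t$ is large.

\begin{lemma}\label{lem:stable}
The drift of $F_t$ is at most $9J_t$.
\end{lemma}
\begin{proof}
Assume $N=N_t\ge1$, since otherwise nothing changes. Write $F=F_t$ and $J=J_t$. Suppose a ticket for $R$ destroys $\gamma_RN^2$ of the ordered pairs counted by $F$, so that $0\le\gamma_R\le F\le1$. Let $F'$ be the new value. We claim that
\begin{equation}\label{eq:jump}
F'-F\le-\gamma_R+2\delta_RF+8\delta_R^2 .
\end{equation}
If $\delta_R\le1/2$, then $F'=(F-\gamma_R)(1-\delta_R)^{-2}$ and $(1-\delta_R)^{-2}\le1+2\delta_R+8\delta_R^2$. This gives the claim. If $\delta_R>1/2$, the right side exceeds $1$, and the claim is trivial.

An ordered pair $(u,v)$ is destroyed at rate $2-c(u,v)$, and this also holds when $u=v$. By (\ref{eq:J}), $\sum_Rx_R\gamma_R\ge2F-J$. Multiply (\ref{eq:jump}) by $x_R$ and sum over $R$. The drift is at most $-(2F-J)+2F+8J=9J$.
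\end{proof}

By Lemma~\ref{lem:stable} and Fact~\ref{fact:dynkin}, every $t\in[T-L_{i+1},T-L_i]$ satisfies
\[
\avg{F_{T-L}}\le\avg{F_t}+9\Delta_i .
\]
By (\ref{eq:J}), $F_t\le J_t/\theta$. By Observation~\ref{obs:scales}, the interval has length at least $1/\theta$. So the average of $\avg{F_t}$ over the interval is at most $\Delta_i$. This proves Lemma~\ref{lem:heavy} and completes the proof of Theorem~\ref{thm:main}.

\end{document}
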